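# Macdonald operators and positivity of the Hausel–Letellier–Rodriguez-Villegas polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sum of products of Macdonald functions which Hausel, Letellier and Rodriguez-Villegas (HLRV) attached to a punctured curve. We prove their conjecture that its plethystic logarithm yields polynomials with non-negative integer coefficients, for every genus, rank and number of punctures. These polynomials turn out to be characters of finite-dimensional representations, so they are also Schur positive and unimodal. The proof uses complexes of sheaves. It applies to any factorizable vector bundle on the Hilbert schemes of points of the plane.

## 1. Introduction and notation

In refined topological string theory, the BPS numbers of a local curve are read off from the plethystic logarithm of a sum over partitions. They are expected to be dimensions of vector spaces, although the sum has both poles and signs. For a curve of genus $g\ge0$ with $k\ge1$ punctures, the sum is [HLRV, CDDP]

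$$
\Omega:=\sum_\lambda \mathcal H_\lambda\prod_{i=1}^k\tilde H_\lambda(X_i;z^2,w^2),\qquad
\mathcal H_\lambda:=\prod_{s\in\lambda}\frac{(-z^{2a}w^{2l})^r\,(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}. \tag{1.1}
$$

Here $a$ and $l$ are the arm and the leg of the box $s$. The function of HLRV is the case $r=0$. The cases $r>0$ arise for twisted Higgs bundles [Mo] and wild character varieties [HMW]. Let

$$
\mathbb H_n(z,w):=(-1)^{rn}(z^2-1)(1-w^2)\,[\operatorname{Log}\Omega]_n,\qquad
\mathbb H_{\boldsymbol\mu}:=\langle \mathbb H_n,\,h_{\mu^1}\otimes\cdots\otimes h_{\mu^k}\rangle, \tag{1.2}
$$

where $[\ \ ]_n$ is the part of degree $n$ in each alphabet and $\mu^1,\dots,\mu^k$ are partitions of $n$.

HLRV conjectured that $\mathbb H_{\boldsymbol\mu}(-z,w)$ is a polynomial with non-negative integer coefficients, and that it gives the mixed Hodge polynomial of a character variety. The case of a closed curve goes back to [HRV]. Several one-variable specializations have been identified:

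- the $E$-polynomial [HRV, HLRV];
- the Kac polynomial [HLRV2];
- the Poincaré polynomial [S, M2], extended in [Ba] to the Schur coefficients considered by Letellier [L].

In two variables, Mellit [M1] proved polynomiality and integrality, and closed formulas are known for a curve of genus one without punctures [CRV, RW]. To our knowledge, the two-variable positivity has remained open in general.

Our results are the following.

**(i)** $\mathbb H_{\boldsymbol\mu}(-z,w)$ has non-negative integer coefficients for all $g,r,k$ and $\boldsymbol\mu$. For $r=0$ it has the degree predicted by HLRV.

**(ii)** $\mathbb H_n(-z,w)$ is Schur positive in every alphabet. Its coefficients are characters of a double cover of $GL_2$.

**(iii)** The plethystic logarithm attached to any factorizable vector bundle on the Hilbert schemes of $\mathbb C^2$ is, up to an explicit sign and denominator, the character of a finite-dimensional representation.

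In section 2 we use the method of Awata and Kanno [AK], who met the same denominators in the refined Hopf link. They write the insertions as Macdonald operators in the power sums, let them act on the Cauchy kernel, and divide by the kernel to obtain a finite expression. For a family of cases of (1.1), this method gives a sum over connected graphs. That sum is visibly a polynomial, but it has signs.

To prove positivity in general, we work with complexes of sheaves. We remove from them the structure sheaves of the diagonals in $(\mathbb C^2)^n$ by taking cones. The positivity proof does not depend on the operator computation.

Three further ideas come from earlier work. The expression of (1.1) by Euler characteristics on Hilbert schemes rests on Haiman's theorems [H1, H2] and appears in [CDDP]. That factorizable sheaves give a plethystic exponential of *virtual* classes is shown in [O, §5.3]. The support condition which fixes the signs is that of perverse coherent sheaves [AB], and Bezrukavnikov [Be] used semismallness to verify it for the Springer resolution. The new step is theorem 3.1, by which this condition makes the virtual classes effective.

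Section 2 contains the operator computation. Section 3 states the decomposition theorem for complexes, and section 4 applies it to Hilbert schemes. The conjecture is proved in section 5. Section 6 gives an example and says what remains open. Appendix A collects the facts that we quote, and appendix B proves theorem 3.1.

**Notations.** We put $q:=z^2$, $t:=w^2$, $M:=(1-q)(1-t)$ and $B_\lambda:=\sum_{(i,j)\in\lambda}q^{j-1}t^{i-1}$. The symbols $\tilde H_\lambda$, $s_\lambda$ and $h_\lambda$ denote the modified Macdonald, Schur and complete symmetric functions, and $\langle\ ,\ \rangle$ is the Hall scalar product. We write $\operatorname{Exp}[f]:=\exp\sum_{j>0}p_j[f]/j$, where $p_j$ raises every variable to the $j$-th power, and $\operatorname{Log}$ for its inverse.

The plane is $\mathbb A:=\mathbb C^2$. The group

$$
\widetilde{GL}_2:=\{(h,\mathsf s)\in GL_2\times\mathbb C^*\mid \det h=\mathsf s^2\}
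$$

acts on the coordinate functions of $\mathbb A$ through $h$. On its maximal torus we write $h=\operatorname{diag}(z^2,w^2)$ and $\mathsf s=zw$. Its irreducible characters are $(zw)^a h_b(z^2,w^2)$ with $a\in\mathbb Z$ and $b\ge0$. Throughout, $K=\widetilde{GL}_2\times K'$, where $K'$ is reductive and acts trivially on $\mathbb A$.

## 2. Macdonald operators on the Cauchy kernel

In this section $g=r=0$.

### 2.1 Power sum realization

Let

$$
D(u)f[X]:=\operatorname{Exp}[-uX]\,f[X+M/u],\qquad D_0:=\oint\frac{du}{2\pi i u}D(u),
$$

where $\oint$ takes the constant term. Up to normalization and a change of the power sums, $D_0$ is the operator $H^1$ of [AK]. It satisfies $D_0\tilde H_\lambda=(1-MB_\lambda)\tilde H_\lambda$ [GHT].

For $k=2$ the sum (1.1) is the Cauchy kernel $\Pi=\operatorname{Exp}[-XX'/M]$. Each $D(u)$ shifts the power sums of $X$, so

$$
\frac{D(u_m)\cdots D(u_1)\Pi}{\Pi}=\prod_{i=1}^m\operatorname{Exp}[-u_iX-X'/u_i]\prod_{i<j}\bigl(1-M\kappa(u_i/u_j)\bigr), \tag{2.1}
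$$

where $\kappa(u):=u/\bigl((1-qu)(1-tu)\bigr)$ is expanded in powers of $u$.

### 2.2 The connected part

Take $k=m+2$. Let $\mathbb H^{(m)}$ be the sum over $n$ of the pairing of $\mathbb H_n$ with $h_{n-1}h_1$ in each of the last $m$ alphabets.

**Proposition 2.1.** *For $m\ge2$,*

$$
\mathbb H^{(m)}=\oint\prod_{i=1}^m\frac{du_i}{2\pi i u_i}\operatorname{Exp}[-u_iX-X'/u_i]\ \sum_{\Gamma}(-M)^{|\Gamma|-m+1}\prod_{\{i<j\}\in\Gamma}\kappa(u_i/u_j), \tag{2.2}
$$

*where $\Gamma$ runs over the connected simple graphs on $\{1,\dots,m\}$ and $|\Gamma|$ is the number of edges.*

*Proof.* Put $X_{i+2}=1+\epsilon_i$. The pairing is then the coefficient of $\epsilon_1\cdots\epsilon_m$, to which the terms of $\operatorname{Log}$ containing $p_j$ with $j\ge2$ do not contribute. Since $\tilde H_\lambda[1+\epsilon]=1+\epsilon B_\lambda+O(\epsilon^2)$, we find that $\mathbb H^{(m)}$ is $-M$ times the $m$-th cumulant of $B_\lambda$ for the weights $\mathcal H_\lambda\tilde H_\lambda(X)\tilde H_\lambda(X')/\Pi$.

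This equals $(-M)^{1-m}$ times the $m$-th cumulant of $1-MB_\lambda$, whose moments are the constant terms of (2.1). Expand the last product in (2.1) as a sum over graphs. The constant term factors over connected components, so the cumulant is the sum over connected graphs. ∎

A connected graph has at least $m-1$ edges, so (2.2) has no poles. For $m=n=2$ it gives

$$
\mathbb H_{(1^2),(1^2),(1^2),(1^2)}=q+t+4. \tag{2.3}
$$

For $m\ge3$ the powers of $-M$ hide the positivity.

## 3. Perverse systems

We now set up the analogue for complexes of passing to the connected part.

Let $I$ be a set with $n$ elements, $Y:=\mathbb A^I$ and $G:=K\times S_I$. For set partitions of $I$ we write $\pi\le\sigma$ if $\pi$ refines $\sigma$, and $\hat1$ for the partition with one block. For a set partition $\pi$ we use the following notation.

- $d(\pi)$ is $n$ minus the number of blocks, and $G_\pi\subset G$ is the stabilizer of $\pi$.
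- $\Delta_\pi\subset Y$ is the subspace where the points in each block coincide. Its codimension is $2d(\pi)$.
- $U_\pi\subset Y$ is the open set where points in different blocks are distinct.
- $N_\pi\subset Y$ is the subspace where each block has center of mass $0$. We have $Y=\Delta_\pi\oplus N_\pi$, with projection $p_\pi:Y\to N_\pi$.

Let $Y_d$ be the reduced union of the $\Delta_\pi$ with $d(\pi)=d$. We set $Y_d=Y$ for $d<0$. By a complex we mean an object of the bounded derived category of equivariant coherent sheaves, and $A^\vee:=R\mathcal Hom(A,\mathcal O)$.

A *system* consists of a $G_\sigma$-equivariant complex $\bar A_\sigma$ on $N_\sigma$ for each $\sigma$, subject to the following condition. With $A_\sigma:=p_\sigma^*\bar A_\sigma$ and $A:=A_{\hat1}$, there are $G_\sigma$-equivariant isomorphisms

$$
A_\sigma|_{U_\sigma}\cong A|_{U_\sigma}. \tag{3.1}
$$

We require no compatibility between these isomorphisms. The system is *perverse* if

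$$
H^i(A)\ \text{ and }\ H^i(A^\vee)\ \text{ are supported on }Y_i\ \text{ for every }i. \tag{3.2}
$$

**Theorem 3.1.** *For a perverse system there is a $G$-equivariant sheaf $\bigoplus_\pi V_\pi\otimes\mathcal O_{\Delta_\pi}$, where $G$ permutes the summands and $V_\pi$ is a finite-dimensional representation of $G_\pi$, such that for every $\sigma$*

$$
[A_\sigma]=\sum_{d\ge0}(-1)^d\Bigl[\bigoplus_{\pi\le\sigma,\ d(\pi)=d}V_\pi\otimes\mathcal O_{\Delta_\pi}\Bigr] \tag{3.3}
$$

*in the Grothendieck group of $G_\sigma$-equivariant coherent sheaves on $Y$.*

The essential point is that the $V_\pi$ are actual representations, not virtual ones. The proof occupies appendix B.

## 4. Factorizable bundles on the Hilbert scheme

### 4.1 Definition and examples

Fix a central involution $\varepsilon\in K$ which acts trivially on $\mathbb A$. It defines a parity on equivariant bundles. The supercharacter $\operatorname{sch}$ is the function $\gamma\mapsto\operatorname{tr}(\varepsilon\gamma)$, and for a complex we take the alternating sum over its cohomology. Tensor factors are permuted with the Koszul sign rule.

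For each $n\ge1$, let $E_n$ be a vector bundle on $\operatorname{Hilb}_n:=\operatorname{Hilb}^n(\mathbb A)$ which is equivariant under $K$ and the translations. Consider the union map to $\operatorname{Hilb}_{n_1+\dots+n_m}$, defined on the open subset of $\prod_i\operatorname{Hilb}_{n_i}$ where the subschemes are pairwise disjoint. We call $E=(E_n)$ *factorizable* if, for all $n_1,\dots,n_m$, the pullback of $E_{n_1+\dots+n_m}$ is isomorphic to $E_{n_1}\boxtimes\cdots\boxtimes E_{n_m}$. The isomorphism must be equivariant for $K$ and for the permutations of factors with equal $n_i$.

Tensor products and duals of factorizable bundles are factorizable. We need three examples.

1. The union map is étale, so the cotangent bundle $T^*$ pulls back to the direct sum of the cotangent bundles. Hence $\Lambda^\bullet T^*$ is factorizable, with parity given by the degree. The same holds if $T^*$ is twisted by a character of $K$.
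2. The tautological bundle $\mathcal B$ also pulls back to a direct sum. Hence $\mathcal D:=\det\mathcal B$ is factorizable, with parity $n$.
3. Let $\mathcal P$ be the Procesi bundle and $V$ a vector space. By (A3), $\mathcal P$ pulls back to the bundle induced from $\prod_i S_{n_i}$. Hence $\mathcal P(V):=(\mathcal P\otimes V^{\otimes n})^{S_n}$ is factorizable and even.

### 4.2 Positivity of the logarithm

For a representation $W$ of $K\times S_n$, let $\operatorname{sFrob}W$ be its supercharacter, written as a symmetric function in $X$ by the Frobenius map.

**Theorem 4.1.** *If $E$ is factorizable, there are finite-dimensional representations $W_n$ of $K\times S_n$ such that*

$$
1+\sum_{n\ge1}\sum_{|\lambda|=n}\frac{\operatorname{sch}(E_n|_\lambda)\,\tilde H_\lambda(X;q,t)}{\prod_{s\in\lambda}(1-q^{a+1}t^{-l})(1-q^{-a}t^{l+1})}
=\operatorname{Exp}\Bigl[\sum_{n\ge1}(-1)^{n-1}\frac{\operatorname{sFrob}W_n}{M}\Bigr]. \tag{4.1}
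$$

*Proof.* Let $\mathcal X_I$ be the isospectral Hilbert scheme, with its maps $\rho:\mathcal X_I\to\operatorname{Hilb}_n$ and $f:\mathcal X_I\to Y$. Put

$$
\mathcal R_I:=Rf_*\rho^*E_n,\qquad \mathcal R_\sigma:=\boxtimes_{b\in\sigma}\mathcal R_b .
$$

The global sections of $\mathcal R_I$ are $R\Gamma(\operatorname{Hilb}_n,\mathcal P\otimes E_n)$. By (A2) and (A4), their Frobenius supercharacter is the $n$-th term on the left of (4.1).

*Step 1: the $\mathcal R_\sigma$ form a perverse system.* The center of mass splits off a factor $\mathbb A$ from $\mathcal X_b$ and from $\mathbb A^b$. Since $E$ is equivariant under translations, $\mathcal R_\sigma$ is pulled back from $N_\sigma$. Condition (3.1) follows from (A3), the factorization of $E$ and the Künneth formula.

By (A1), the fiber of $f$ over a point of $Y_d\setminus Y_{d+1}$ has dimension $d$. So $R^if_*$ of any coherent sheaf is supported on $Y_i$. Since $\mathcal X_I$ is Cohen–Macaulay of dimension $2n$, Grothendieck duality gives

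$$
\mathcal R_I^\vee=Rf_*\bigl(\rho^*E_n^*\otimes\omega_{\mathcal X_I}\otimes f^*\omega_Y^{-1}\bigr),
$$

where $\omega_{\mathcal X_I}$ is a sheaf. This proves both halves of (3.2).

*Step 2: identification of the multiplicities.* Apply theorem 3.1 and put $W_n:=V_{\hat1}$. Let $C_I$ be the sheaf $W_n\otimes\mathcal O_{\Delta_{\hat1}}$ placed in degree $n-1$, and let $C_\pi:=\boxtimes_{b\in\pi}C_b$. We prove by induction on $n$ that

$$
\operatorname{sch}\mathcal R_I=\operatorname{sch}\bigoplus_\pi C_\pi\quad\text{on }G. \tag{4.2}
$$

Let $\sigma\ne\hat1$. An element $\gamma\in G_\sigma$ permutes the blocks of $\sigma$ in cycles. Its supertrace on an external product over these blocks is a product over the cycles. A cycle of length $j$ contributes the supertrace of $\gamma^j$ on one of its factors. The induction hypothesis for the blocks therefore gives

$$
\operatorname{sch}\mathcal R_\sigma=\operatorname{sch}\bigoplus_{\pi\le\sigma}C_\pi\quad\text{on }G_\sigma .
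$$

Compare this with (3.3). By induction on $d(\sigma)$, the complexes $C_\sigma$ and $V_\sigma\otimes\mathcal O_{\Delta_\sigma}[-d(\sigma)]$ have the same supercharacter on $G_\sigma$ for every $\sigma\neq\hat1$. For $\sigma=\hat1$ they agree by definition. Now (3.3) for $\sigma=\hat1$ is (4.2).

*Step 3.* Under the Frobenius map, the sum over set partitions in (4.2) becomes $\operatorname{Exp}$. The complex $C_I$ contributes $(-1)^{n-1}\operatorname{sFrob}W_n/M$. This gives (4.1). ∎

## 5. The HLRV conjecture

### 5.1 Statement

Let $\mathcal M_{\boldsymbol\mu}$ be the $GL_n$ character variety of the punctured curve, with generic semisimple local monodromies whose eigenvalues have multiplicities $\mu^1,\dots,\mu^k$. When it is non-empty, it is smooth of dimension $d_{\boldsymbol\mu}=n^2(2g-2+k)-\sum_{i,j}(\mu^i_j)^2+2$ [HLRV]. The following is part (i) of [HLRV, Conjecture 1.2.1], with the empty case made explicit.

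**Conjecture 5.1.** *For $r=0$, the function $\mathbb H_{\boldsymbol\mu}(-z,w)$ is a polynomial with non-negative integer coefficients. If $\mathcal M_{\boldsymbol\mu}$ is non-empty, it has degree $d_{\boldsymbol\mu}$ in each variable.*

**Theorem 5.2.** *For all $g,r\ge0$ and $k,n\ge1$, the function $\mathbb H_n(-z,w)$ is a finite sum, with non-negative integer coefficients, of the terms*

$$
(zw)^a\,h_b(z^2,w^2)\,s_{\lambda^1}(X_1)\cdots s_{\lambda^k}(X_k),\qquad a,b\ge0. \tag{5.1}
$$

*Moreover, conjecture 5.1 holds, and for $r=0$ we have $\mathbb H_{\boldsymbol\mu}=0$ when $\mathcal M_{\boldsymbol\mu}$ is empty.*

### 5.2 Positivity

Let $K'=\mathbb C^*\times\prod_{i<k}GL(V_i)$. Write $\xi$ for the standard character of $\mathbb C^*$, and $X_i$ for the eigenvalues on $V_i$. Define

$$
E_n:=\xi^n\mathsf s^{gn}\otimes\mathcal D^{\otimes(g-1+r)}\otimes\bigl(\Lambda^\bullet(\mathsf s^{-1}T^*)\bigr)^{\otimes g}\otimes\bigotimes_{i=1}^{k-1}\mathcal P(V_i). \tag{5.2}
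$$

With the parities of subsection 4.1, the summand of total exterior degree $j$ has parity $n(g-1+r)+j$. This is the parity defined by the central involution

$$
\varepsilon:\quad h=1,\quad \mathsf s=-1,\quad \xi=(-1)^{r-1}.
$$

Hence $E$ is factorizable.

For one box put $\alpha=q^{a+1}t^{-l}$ and $\beta=q^{-a}t^{l+1}$. Then

$$
\begin{aligned}
(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})&=(-q^at^l)(1-\alpha)(1-\beta),\\
(z^{2a+1}-w^{2l+1})^2&=(-q^at^l)\,zw\Bigl(1-\frac{\alpha}{zw}\Bigr)\Bigl(1-\frac{\beta}{zw}\Bigr).
\end{aligned}
$$

By (A4), the weights of $T^*|_\lambda$ are the $\alpha$ and $\beta$ of all the boxes, and $\operatorname{sch}\mathcal D|_\lambda=\prod_s(-q^at^l)$. So for $X=X_k$ the left side of (4.1) is $\Omega$, with its part of degree $n$ multiplied by $\xi^n$. Theorem 4.1 gives

$$
\operatorname{sFrob}W_n=(-1)^{n-1}\xi^nM\,[\operatorname{Log}\Omega]_n .
$$

The ordinary character is obtained from the supercharacter by multiplying the argument by $\varepsilon$. This sends $z$ to $-z$ and $\xi$ to $(-1)^{r-1}\xi$. By (1.2), the ordinary Frobenius character is therefore

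$$
\operatorname{Frob}W_n=\xi^n\,\mathbb H_n(-z,w). \tag{5.3}
$$

Take $\dim V_i\ge n$ and decompose $W_n$ into irreducible representations. This writes $\mathbb H_n(-z,w)$ as a sum of terms (5.1) with $a\in\mathbb Z$. No denominator in (1.1) is divisible by $z$ or by $w$, so $\mathbb H_n$ has no pole along $z=0$ or $w=0$. The terms cannot cancel, and hence $a\ge0$.

Since $\langle s_\lambda,h_\mu\rangle\ge0$, the polynomial $\mathbb H_{\boldsymbol\mu}(-z,w)$ has non-negative integer coefficients. By (5.1), it is symmetric in $z$ and $w$.

### 5.3 The degree

Let $r=0$. Mellit [M2] proved that

$$
\sum_i\dim H_c^i(\mathcal M_{\boldsymbol\mu})\,v^i=v^{d_{\boldsymbol\mu}}\,\mathbb H_{\boldsymbol\mu}(-1,v).
$$

By subsection 5.2, no monomials of $\mathbb H_{\boldsymbol\mu}(-z,w)$ cancel when we put $z=1$. If $\mathcal M_{\boldsymbol\mu}$ is empty, it follows that $\mathbb H_{\boldsymbol\mu}=0$. Otherwise the left side has degree $2d_{\boldsymbol\mu}$. Then $\mathbb H_{\boldsymbol\mu}$ has degree $d_{\boldsymbol\mu}$ in $w$, and by symmetry also in $z$. This completes the proof of theorem 5.2. ∎

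In particular, the constant term (2.2) is Schur positive in $X$ and $X'$, with coefficients in $\mathbb Z_{\ge0}[q,t]$.

## 6. Towards the mixed Hodge polynomial

We illustrate the construction for $n=2$ and $g=r=0$. After removing the center of mass, $f$ is the blow-up of $\mathbb C^2$ at the origin, whose ideal we denote by $\mathfrak m$.

Consider the summand of (5.2) with $s_{(1^2)}$ in exactly $j$ of the first $k-1$ alphabets. It is $\mathcal D^{\otimes(j-1)}$. For $j\ge1$ it gives

$$
\mathcal R=\mathfrak m^{j-1}\otimes\mathrm{sgn}^{j-1},\qquad W_2=(\mathcal O/\mathfrak m^{j-1})\otimes\mathrm{sgn}^{j-1},
$$

and for $j=0$ it gives $W_2=0$. Thus a product of Schur functions containing $s_{(1^2)}$ in exactly $J$ of the $k$ alphabets occurs in $\mathbb H_2$ with coefficient

$$
h_{J-3}(q,t)+h_{J-5}(q,t)+\cdots .
$$

For $k=4$, the sum over all such products is $4+(q+t)$, in agreement with (2.3).

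HLRV further conjecture that $\mathbb H_{\boldsymbol\mu}$ determines the weight filtration on the cohomology of $\mathcal M_{\boldsymbol\mu}$. We do not prove this. Theorem 5.2 establishes two numerical consequences of that picture: positivity, and the unimodality that corresponds to the curious hard Lefschetz property [HRV]. The remaining problem is to identify the space $W_n$ of (5.3), with its $SL_2$ action, with the cohomology of the character variety.

## Appendix A. Hilbert schemes and Macdonald functions

The scheme $\operatorname{Hilb}_n$ is smooth of dimension $2n$. The isospectral Hilbert scheme $\mathcal X_I$ is the reduced fiber product of $\operatorname{Hilb}_n$ and $\mathbb A^I$ over $\operatorname{Sym}^n\mathbb A$. The map $f:\mathcal X_I\to\mathbb A^I$ is projective. We use the following results.

**(A1)** [Br] The subschemes of length $m$ supported at a given point form a variety of dimension $m-1$.

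**(A2)** [H1] The scheme $\mathcal X_I$ is Cohen–Macaulay, and $\mathcal P:=\rho_*\mathcal O_{\mathcal X_I}$ is a vector bundle of rank $n!$. The Frobenius character of its fiber at the monomial ideal $\lambda$ is $\tilde H_\lambda(X;q,t)$.

**(A3)** [H1, Lemma 3.3.1] Over $U_\sigma$, the union of subschemes identifies $\prod_{b\in\sigma}\mathcal X_b$ with $\mathcal X_I$.

**(A4)** [H2] The cotangent space at $\lambda$ has character $\sum_{s\in\lambda}(q^{a+1}t^{-l}+q^{-a}t^{l+1})$, and $\mathcal B|_\lambda$ has character $B_\lambda$. For an equivariant vector bundle $\mathcal E$,

$$
\sum_i(-1)^i\operatorname{ch}H^i(\operatorname{Hilb}_n,\mathcal E)=\sum_{|\lambda|=n}\frac{\operatorname{ch}\mathcal E|_\lambda}{\prod_{s\in\lambda}(1-q^{a+1}t^{-l})(1-q^{-a}t^{l+1})}.
$$

## Appendix B. Proof of theorem 3.1

We write $H^i_Z$ for the local cohomology sheaves with support in $Z$. Let $N_{\sigma,e}$ be the reduced union of the $\Delta_\pi\cap N_\sigma$ with $\pi\le\sigma$ and $d(\pi)=e$. The following facts are immediate from the definitions.

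- **(a)** The map $p_\sigma:U_\sigma\to N_\sigma$ is smooth and surjective. The inverse image of $N_{\sigma,e}$ is $Y_e\cap U_\sigma$. Also $N_{\sigma,d(\sigma)}=\{0\}$.
- **(b)** The set $Y\setminus U_\sigma$ has codimension at least two in each fiber of $p_\sigma$, and in each $\Delta_\pi$ with $\pi\le\sigma$. If $\pi\not\le\sigma$, then $\Delta_\pi\cap U_\sigma=\emptyset$.
- **(c)** The set $Y_d\setminus Y_{d+1}$ is the disjoint union of the $S_\pi:=\Delta_\pi\cap U_\pi$ with $d(\pi)=d$.

Fix a perverse system.

**Lemma B.1.** *(1) We have $H^i_{Y_e}(A)=0$ for $e\ge0$ and $i<e$.*

*(2) For each $\pi$, the module $T_\pi:=H_{\{0\}}^{d(\pi)}(\bar A_\pi)$ is finite-dimensional.*

*Proof.* (1) For a coherent sheaf $\mathcal G$, the complex $R\Gamma_{Y_e}R\mathcal Hom(\mathcal G,\mathcal O)$ lies in degrees at least the codimension of $Y_e\cap\operatorname{supp}\mathcal G$. Apply this to $\mathcal G=H^j(A^\vee)$ and use $A=(A^\vee)^\vee$. By (3.2), this sheaf contributes to $R\Gamma_{Y_e}A$ only in degrees at least $2\max(e,j)-j\ge e$.

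(2) Put $d=d(\pi)$, so that $\dim N_\pi=2d$. By local duality, $T_\pi$ is the Matlis dual of the stalk of $H^d(\bar A_\pi^\vee)$ at the origin. By (3.1), (3.2) and (a), this coherent sheaf is supported at the origin. ∎

Suppose that $A\ne0$, and let $H^i(A)$ be its lowest non-zero cohomology sheaf. Lemma B.1 with $e=0$ gives $i\ge0$, and (3.2) gives $H^i_{Y_i}(A)=H^i(A)\neq0$. We may therefore define $d$ as the **largest** non-negative integer with

$$
F:=H^d_{Y_d}(A)\ne0 .
$$

Let $F_0\subset F$ be the subsheaf annihilated by the ideal of $Y_d$. It is non-zero.

**Lemma B.2.** *We have $F_0\cong\bigoplus_{d(\pi)=d}V'_\pi\otimes\mathcal O_{\Delta_\pi}$ equivariantly, where $V'_\pi$ is the socle of $T_\pi$.*

*Proof.* The complex $R\Gamma_{Y_d}A$ begins in degree $d$ with $F$. By lemma B.1 and the maximality of $d$, the complex

$$
R\Gamma_{Y_{d+1}}R\Gamma_{Y_d}A=R\Gamma_{Y_{d+1}}A
$$

lies in degrees at least $d+2$. Hence $H^0_{Y_{d+1}}(F)=H^1_{Y_{d+1}}(F)=0$. This means that $F=\iota_*\iota^*F$, where $\iota$ is the inclusion of $Y\setminus Y_{d+1}$. Since $\iota_*$ is left exact, we also have $F_0=\iota_*\iota^*F_0$.

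Let $d(\pi)=d$. By (3.1) and (a), $F|_{U_\pi}=p_\pi^*T_\pi$, so $F_0|_{U_\pi}=V'_\pi\otimes\mathcal O_{S_\pi}$. By (b), $\iota_*\mathcal O_{S_\pi}=\mathcal O_{\Delta_\pi}$. The lemma now follows from (c). ∎

Put $L:=F_0[-d]$. There is a canonical morphism

$$
L\to F[-d]\to R\Gamma_{Y_d}A\to A. \tag{B.1}
$$

By (a), lemma B.1(1) descends to $\bar A_\sigma$, with $N_{\sigma,e}$ in place of $Y_e$. The same construction, with the same $d$, therefore gives a morphism $\bar L_\sigma\to\bar A_\sigma$. Let $\bar A'_\sigma$ be its cone.

The construction is functorial and commutes with smooth pullback. So on $U_\sigma$, the isomorphism (3.1) identifies the pullback of this morphism with (B.1). It follows that $\bar L_\sigma$ is coherent and that the $\bar A'_\sigma$ again form a system. The complex $A'=p_{\hat1}^*\bar A'_{\hat1}$ is the cone of (B.1).

**Lemma B.3.** *For every $\sigma$, there is a $G_\sigma$-equivariant isomorphism*

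$$
p_\sigma^*\bar L_\sigma\cong\bigoplus_{\pi\le\sigma,\ d(\pi)=d}V'_\pi\otimes\mathcal O_{\Delta_\pi}[-d].
$$

*Proof.* Both sides are coherent sheaves placed in degree $d$. They agree on $U_\sigma$ by lemma B.2 and (b). Both have depth at least two along $Y\setminus U_\sigma$. For the right side this follows directly from (b). For the left side it follows from (b) and the depth formula for the flat map $p_\sigma$. Hence both are the direct image of their restriction to $U_\sigma$. ∎

**Lemma B.4.** *The system $(\bar A'_\sigma)$ is perverse.*

*Proof.* The sheaf $H^i(A')$ is an extension of a subsheaf of $H^{i+1}(L)$ by a quotient of $H^i(A)$. The sheaf $H^{i+1}(L)$ is non-zero only for $i=d-1$, and then it is supported on $Y_d\subset Y_{d-1}$. So $H^i(A')$ is supported on $Y_i$.

Since $\Delta_\pi$ is smooth of codimension $2d$, lemma B.2 shows that $L^\vee$ is a sheaf placed in degree $d$ and supported on $Y_d$. Consider the triangle $A'^\vee\to A^\vee\to L^\vee$. It remains to show that the cokernel of

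$$
H^d(A^\vee)\to H^d(L^\vee)
$$

is supported on $Y_{d+1}$. On $U_\pi$ with $d(\pi)=d$, this map is pulled back from $H^d(\bar A_\pi^\vee)\to H^d(\bar L_\pi^\vee)$. By local duality, the latter is dual to the inclusion $V'_\pi\subset T_\pi$, so it is surjective. By (c), the cokernel vanishes outside $Y_{d+1}$. ∎

We can now repeat the passage from $A$ to $A'$. To see that the process stops, put

$$
\ell_e:=\sum_{d(\pi)=e}\dim T_\pi ,
$$

which is finite by lemma B.1. If $d(\pi)<d$, then $\bar L_\pi=0$, and $T_\pi$ is unchanged. If $d(\pi)=d$, then $\bar L_\pi=V'_\pi[-d]$, and $T_\pi$ is replaced by $T_\pi/V'_\pi$. Some $V'_\pi$ is non-zero, so $(\ell_0,\dots,\ell_{n-1})$ decreases strictly in the lexicographic order.

After finitely many steps we therefore reach $A=0$. Then every $\bar A_\sigma$ vanishes, by (3.1) and (a). Let $V_\pi$ be the direct sum of the representations $V'_\pi$ obtained at all the steps. Adding the classes given by lemma B.3 yields (3.3). ∎

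## References

[AB] D. Arinkin and R. Bezrukavnikov, *Perverse coherent sheaves*, Mosc. Math. J. 10 (2010).

[AK] H. Awata and H. Kanno, *Macdonald operators and homological invariants of the colored Hopf link*, J. Phys. A 44 (2011).

[Ba] M. Ballandras, *Intersection cohomology of character varieties for punctured Riemann surfaces*, J. Éc. polytech. Math. 10 (2023).

[Be] R. Bezrukavnikov, *Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone*, Represent. Theory 7 (2003).

[Br] J. Briançon, *Description de* $\mathrm{Hilb}^n\mathbb C\{x,y\}$, Invent. Math. 41 (1977).

[CDDP] W.-y. Chuang, D.-E. Diaconescu, R. Donagi and T. Pantev, *Parabolic refined invariants and Macdonald polynomials*, Comm. Math. Phys. 335 (2015).

[CRV] E. Carlsson and F. Rodriguez-Villegas, *Vertex operators and character varieties*, Adv. Math. 330 (2018).

[GHT] A. Garsia, M. Haiman and G. Tesler, *Explicit plethystic formulas for Macdonald $q,t$-Kostka coefficients*, Sém. Lothar. Combin. 42 (1999).

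[H1] M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001).

[H2] M. Haiman, *Vanishing theorems and character formulas for the Hilbert scheme of points in the plane*, Invent. Math. 149 (2002).

[HLRV] T. Hausel, E. Letellier and F. Rodriguez-Villegas, *Arithmetic harmonic analysis on character and quiver varieties*, Duke Math. J. 160 (2011).

[HLRV2] T. Hausel, E. Letellier and F. Rodriguez-Villegas, *Positivity for Kac polynomials and DT-invariants of quivers*, Ann. of Math. 177 (2013).

[HMW] T. Hausel, M. Mereb and M. L. Wong, *Arithmetic and representation theory of wild character varieties*, J. Eur. Math. Soc. 21 (2019).

[HRV] T. Hausel and F. Rodriguez-Villegas, *Mixed Hodge polynomials of character varieties*, Invent. Math. 174 (2008).

[L] E. Letellier, *Character varieties with Zariski closures of $GL_n$-conjugacy classes at punctures*, Selecta Math. 21 (2015).

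[M1] A. Mellit, *Integrality of Hausel–Letellier–Villegas kernels*, Duke Math. J. 167 (2018).

[M2] A. Mellit, *Poincaré polynomials of character varieties, Macdonald polynomials and affine Springer fibers*, Ann. of Math. 192 (2020).

[Mo] S. Mozgovoy, *Solutions of the motivic ADHM recursion formula*, Int. Math. Res. Not. (2012).

[O] A. Okounkov, *Lectures on K-theoretic computations in enumerative geometry*, arXiv:1512.07363.

[RW] E. Rains and S. O. Warnaar, *A Nekrasov–Okounkov formula for Macdonald polynomials*, J. Algebraic Combin. 48 (2018).

[S] O. Schiffmann, *Indecomposable vector bundles and stable Higgs bundles over smooth projective curves*, Ann. of Math. 183 (2016).
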